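# On stability of tangent bundles of Fano manifolds of coindex at most 8

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a complex Fano manifold with $b_2(X)=1$, of dimension $n$ and index $r$. A Kähler–Einstein metric on $X$ makes $T_X$ stable, and for a long time $T_X$ was expected to be stable even without such a metric. This is true for $r=1$ (Reid [Re]). Peternell and Wiśniewski [PW, Theorem 3] proved it for $n\le4$ and for $r\ge n-2$, under a hypothesis on smooth divisors later verified by Mella [Me]. Hwang [H1] obtained stability for $n=5$ and semistability for $n=6$. The methods of Hwang and Mok give stability if $r>(n+1)/2$ and the generator of $\operatorname{Pic}X$ is very ample [H2].

In general the expectation is false. Kanemitsu [Ka] found horospherical counterexamples, the smallest of which has $n=14$ and $r=6$. We show that this example marks the exact limit of the theorem of Peternell and Wiśniewski.

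**Theorem 1.** *Let $X$ be a Fano $n$-fold of index $r$ with $b_2(X)=1$. Then $T_X$ is stable in each of the following cases:*

1. *$r\ge n-7$;*
2. *$r\ge (n-1)/2$;*
3. *$n\le 9$, or $n\le 11$ and $r\ne2$.*

Kanemitsu's example has $r=n-8=(n-2)/2$, so both (1) and (2) are optimal. We do not determine the least dimension of a counterexample. By (3) it lies between 10 and 14.

Suppose that $T_X$ is not stable. Among its proper non-zero saturated subsheaves of maximal slope choose one, $F$, of minimal rank $k$. Let $d$ be the least degree of a free rational curve with respect to the ample generator of $\operatorname{Pic}X$. Let $a$ and $b$ be the degrees of $F$ and $T_X/F$ on such a curve. Theorem 1 is a numerical consequence of

**Theorem 2.** *In this situation:*

1. *$b\ge2$ and $k\ge 2a$.*
2. *If $d=1$ and $k=2a$, then $k=2$ and a blow-up of $X$ with smooth centre is a $\mathbf P^2$-bundle. Moreover $n\ge r+8$ and $n\ge 2r+2$.*
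3. *Let $b=2$. If $d=1$, then $k\ge\max(3a,4)$. If $d=2$, then $(a,k)\ne(2,4)$.*

Part (1) is proved in Section 1, part (2) in Sections 2 and 3, and part (3) in Section 4. The main tool is to deform a rational curve while keeping its image in the space of leaves of $F$ fixed.

Several ideas come from earlier work. Restricting $F$ to minimal rational curves is Hwang's approach [H1]. Deforming curves along leaves goes back to Miyaoka and to [BM], and we use the family of leaves as Araujo and Druel do [AD1]. The leaves in Section 2 turn out to be Euler-symmetric, a notion due to Fu and Hwang [FH]. Section 3 reconstructs the geometry of the examples in [Ka], and ends with a root-of-unity argument of a kind familiar for manifolds with two projective bundle structures, cf. [Sa]. The use of the branch divisor of a web in Section 4 is suggested by [HM].

## 0. Preliminaries

Let $H$ be the ample generator of $\operatorname{Pic}X$. We also write $H$ for its pull-backs. Degrees of curves refer to $H$.

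A *family* is an irreducible component $M$ of the scheme of free non-constant maps $\mathbf P^1\to X$. We use the following facts [Ko, II.3, II.7, IV.2.9].

- The evaluation maps $M\to X$ are smooth. A general member of $M$ avoids a given set of codimension two and is transversal to a given divisor.
- Rational curves of bounded degree through a general point are free, and a union of two free curves which meet can be smoothed.
- Call a free curve *minimal* if it has degree $d$. A general minimal curve has $f^*T_X=\mathcal O(2)\oplus\mathcal O(1)^{rd-2}\oplus\mathcal O^{n+1-rd}$.

From now on $T_X$ is not stable and $F$ is as above. Put $N=T_X/F$ and $q=n-k$. The sheaf $F$ is stable, and no subsheaf of $N$ has slope greater than $\mu(F)$. Thus
$$a+b=rd,\qquad b/q\le a/k. \tag{1}$$
The bracket $\Lambda^2F\to N$ vanishes for reasons of slope, so $F$ is a foliation. Its leaves are algebraic by [BM], see [Ka, §1].

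**Lemma 0.1.** *At a general point, the tangent directions of the members of a family $M$ generate $T_X$ under Lie brackets.*

**Proof.** They generate a foliation $G$. For general $f\in M$ the Bott connection is a connection on $f^*(T_X/G)$, which therefore has degree 0. But $c_1(T_X/G)>0$ if $G\ne T_X$ [PW, Proposition 2.2]. ∎

Hence a locally defined map which is constant along the members of $M$ is constant. Also, a proper irreducible subvariety through a general point cannot contain all members of $M$ through its own general points.

For a general minimal $f$, the lemma shows that $T_{\mathbf P^1}\to f^*N$ is non-zero. So $b\ge2$, and all summands of $f^*F$ have degree at most 1. It follows that $a\le k$ and $b\le q$.

Let $X\xleftarrow{e}U\xrightarrow{\pi}Y$ be the normalized Chow family of closures of leaves [AD1, §3]. Then $e$ is birational, $\pi$ is equidimensional and $(e,\pi)$ is finite. By the negativity lemma there is an ample $\mathbf Q$-divisor $A$ on $Y$ such that
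$$H-\pi^*A\sim_{\mathbf Q}E,$$
where $E$ is effective and its support is the whole exceptional locus of $e$. Put $Z=e(E)$ and identify $U\setminus E$ with $X\setminus Z$. For $z\in X$ let $\Sigma_z=\pi(e^{-1}(z))$ be the set of leaves through $z$.

A general fibre $U_y$ is denoted by $L$. It is normal, $E|_L\equiv H$ is ample, and $L^\circ=L\setminus E$ is smooth and affine.

## 1. Degenerations of liftings

For $f:\mathbf P^1\to X\setminus Z$ put $\bar f=\pi\circ f$. For a family $M$ let $\Gamma_M\subset X\times Y$ be the closure of the set of pairs $(f(0),\bar f(\infty))$. Write $\dim\Gamma_M=n+\rho(M)$. Then $\rho(M)$ is the rank of the evaluation $H^0(f^*T_X(-0))\to N_{f(\infty)}$ for general $f$. This map factors through $H^0(f^*N(-0))$ and kills the vector field on $\mathbf P^1$ which vanishes at $0$ and $\infty$. So
$$\rho(M)\le\deg f^*N-1. \tag{2}$$

**Lemma 1.1.** *If $g\in M$, $x=g(0)$ and $z=g(\infty)$, then $\{x\}\times\Sigma_z\subset\Gamma_M$.*

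**Proof.** Evaluation at $\infty$ is smooth, so $M\times_XU$ is irreducible. Its natural map to $X\times Y$ sends a dense subset into $\Gamma_M$. ∎

Let $f\in M$ be general. A *lifting* of $\bar f$ is a map $f':\mathbf P^1\to X\setminus Z$ with $\bar f'=\bar f$. By generic smoothness, the liftings which agree with $f$ at $s_1,\dots,s_j$ form at $f$ a smooth variety with tangent space $H^0(f^*F(-\sum s_i))$.

We take limits of graphs of liftings as stable maps to $U\times\mathbf P^1$, marking points over $0$ and $\infty$ when needed. A limit which is not a lifting is called *degenerate*. The fibres of $U\setminus E\to Y$ are affine, so every family of liftings of positive dimension has a degenerate limit. One component $\sigma$ of a limit is a section over $\mathbf P^1$. The other components are *vertical*: they lie in fibres of $\pi$.

**Lemma 1.2.** *In a degenerate lifting, the preimage of $E$ is connected and contains $\sigma$. A vertical component of positive degree which is not contained in $E$ meets $E$ only at the node leading to $\sigma$.*

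**Proof.** Take a one-parameter smoothing with smooth total space and reduced central fibre $\sum T_i$. The pull-back of $E$ is $\sum\theta_iT_i$ with $\theta_i\ge0$. Let $T_i$ be vertical and let $T_{i'}$ be its neighbour in the direction of $\sigma$. Let $T^i$ be the subtree formed by $T_i$ and everything beyond it. Then
$$\theta_{i'}-\theta_i=E\cdot T^i=H\cdot T^i\ge0 .$$
So $\theta$ does not decrease towards $\sigma$, and it increases strictly whenever $H\cdot T^i>0$. Not all $\theta_i$ vanish, since the limit is degenerate. Both claims follow. ∎

Suppose that the liftings pass through the general point $x=f(0)$. In a degenerate limit the marked point then lies on a vertical component as in the lemma. We call this component the *leg*, and its point in $E$ the *foot*. The leg is free, so it has degree at least $d$.

**Lemma 1.3.** *For a minimal family $M$ there are general $f,g\in M$ with $f(\infty)=g(0)$ and $(f(0),\bar g(\infty))\notin\Gamma_M$.*

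**Proof.** By (2) we have $\rho(M)<b\le q$. So a component of the fibre of $\Gamma_M$ over a general $y$ is a proper subvariety of $X$. If the claim failed, it would contain all members of $M$ through its general points, contrary to (0.1). ∎

Apply this to a minimal family with $\rho(M)$ maximal, and smooth $f\cup g$. We get a family $M_2$ of degree $2d$ such that $\Gamma_{M_2}$ is not contained in $\Gamma_{M'}$ for any minimal $M'$.

**Proposition 1.4.** *Let $f\in M_2$ be general.*

(a) *No degenerate lifting through $f(0)$ has a minimal leg whose foot is mapped by $e$ to the same point as all of $\sigma$.*

(b) *We have $k\ge2a$, hence $q\ge2b$. If $k=2a$, then $f^*F=\mathcal O(1)^k$.*

**Proof.** In the situation of (a), Lemma 1.1 would put $(f(0),\bar f(\infty))$ in $\Gamma_{M'}$, where $M'$ is the family of the leg.

If $H^0(f^*F(-2))\neq0$, some degenerate lifting has legs at both $f(0)$ and $f(\infty)$. Both are minimal and all other components have degree 0, contrary to (a). So all summands of $f^*F$ have degree at most 1. Their sum is $2a$. ∎

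This proves Theorem 2(1).

## 2. The leaves in the case $k=2a$

In this section and the next, $d=1$ and $k=2a$.

**Proposition 2.1.** *We have $(L,H)\simeq(\mathbf P^k,\mathcal O(1))$, and $E\cap L$ is a hyperplane.*

**Proof.** Fix a general $f\in M_2$, put $x=f(0)$, and let $s$ be the coordinate on $\mathbf P^1$. Let $p:W\to\mathbf P^1$ be the normalization of the component of $U\times_Y\mathbf P^1$ containing $f$. Put $L=W_0$ and $W^\circ=W\setminus E$.

*Step 1: a $\mathbf C^*$-action on $W$.* The liftings through $x$ near $f$ depend on $k$ parameters and sweep out an open subset of $W$. Complete them to a family $\mathcal T\to\Phi$ of stable maps, marked at $0$ and $\infty$, over a normal projective base of dimension $k$. Then $\mathcal T\to W$ is surjective and generically finite.

In a degenerate member with a leg of degree 1, there is exactly one other component of positive degree. By (1.4a) it is $\sigma$ or it lies between the leg and $\sigma$. Hence every member is a chain joining the two marked points, and $\mathcal T$ is a product over $\mathbf P^1\setminus\{0\}$. Therefore $ds/s$ generates $\omega_{\mathcal T/\Phi}(0+\infty)$, and $\delta=s\partial_s$ is a derivation of $\mathcal O_{\mathcal T}$. It preserves the pull-back of $E$, which consists of components of fibres of $\mathcal T\to\Phi$.

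Compose $\delta$ with the normalized trace. Since $W$ is normal, this gives a vector field $\vartheta$ on $W$ which preserves $E$ and lifts $s\partial_s$. Over $\mathbf P^1\setminus\{0\}$ the field $s\vartheta$ is also regular, and its flow trivializes $(W,E)$ there. So $\vartheta$ generates a $\mathbf C^*$-action which is trivial on $W_\infty$. The action preserves the ample divisor $E+3W_0$ and is therefore algebraic.

*Step 2: $W^\circ$ is the total space of $\mathcal O(1)^k$.* The sheaf of algebras $\mathcal A=p_*\mathcal O_{W^\circ}$ is the union of the equivariant subbundles $p_*\mathcal O(jE)$. Each of them splits equivariantly into line bundles. All weights at $\infty$ vanish, so a summand $\mathcal O(-i)$ has weight $i$ at $0$.

The liftings through $x$ are complete curves covering a dense subset of $W^\circ$, so $H^0(\mathcal A)=\mathbf C$. Thus $\mathcal O(L^\circ)$ is positively graded. Since $L^\circ$ is smooth, it is a polynomial ring with generators of weights $w_1,\dots,w_k\ge1$.

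Extending the generators gives an equivariant map $\operatorname{Sym}\bigl(\bigoplus\mathcal O(-w_j)\bigr)\to\mathcal A$ which is bijective at $0$. For each $i$, the summands of degree $\ge-i$ on the two sides form bundles of equal rank and degree. So the map is an isomorphism. The sections of $W^\circ$ through $x$ depend on $\sum w_j$ parameters, whence all $w_j=1$.

Now $\mathcal T\to W$ joins $x$ to a general point by a unique lifting, so our action has the liftings through $x$ as orbit closures. It acts on $L^\circ=\mathbf A^k$ by homotheties with centre $x$. We may replace $f$ by a general lifting of $\bar f$. So homotheties with general centre, and hence all translations, belong to the linear algebraic group $G=\operatorname{Aut}^0(L,E|_L)$.

*Step 3: the affine structure of $L^\circ$ does not depend on $f$.* The homotheties at $x$ give a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1\oplus\cdots$ of the Lie algebra of $G$. Here $\mathfrak g_{-1}$ consists of the translations, and $\mathfrak g_{\ge0}$ is the Lie algebra of $G_x$.

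Let $R$ be the unipotent radical of $G$. The image of $G_x$ in $G/R$ is parabolic. The flag variety $G/RG_x$ is homotopy equivalent to $L^\circ$, so it is a point. Hence $\mathfrak g_i\subset\operatorname{Lie}R$ for $i\ne0$.

The vectors of $T_xL$ fixed by $R\cap G_x$ form a non-zero subspace determined by $(L,E|_L,x)$. These subspaces define a saturated subsheaf $F'\subset F$. It is invariant under the action of Step 1, so $f^*F'$ is a constant subbundle of $\mathcal O(1)^k$. Thus $\mu(F')=\mu(F)$, and $F'=F$ by stability.

It follows that $[\mathfrak g_{-1},\mathfrak g_1]\subset\mathfrak g_0\cap\operatorname{Lie}R=0$. So $\mathfrak g_{\ge1}=0$ and $R$ is the group of translations. This characterizes the affine structure.

*Step 4.* Let $v\in\mathbf C^k$ be general, and consider the liftings $f+tsv$ as $t\to\infty$. The leg $\gamma$ of the limit is the closure of the affine line $x+\mathbf Cv$. The point $\sigma(s)$ is the end point of the line $f(s)+\mathbf Cv$ in $W_s$.

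Suppose that $\gamma$ has degree 2, so that $e$ contracts $\sigma$. Let $V_y\subset X$ be the closure of the set of end points of general affine lines in $U_y$. Then $V_y$ is constant along $\bar f$, and so it is constant by (0.1). Thus $\Sigma_z=Y$ for the end point $z$ of $\gamma$. Lemma 1.1 and (2) give $q\le2b-1$, contrary to (1.4b).

So $\gamma$ has degree 1. Sections of multiples $jE|_L$ are then polynomials of degree at most $j$ on $\mathbf A^k$. Since $H^k\ge1$, they form a base point free system on $\mathbf P^k$ for divisible $j$. The resulting morphism $\mathbf P^k\to L$ is finite and birational, hence an isomorphism. ∎

## 3. Foliations by linear spaces

An equidimensional polarized morphism of normal varieties with general fibre $(\mathbf P^k,\mathcal O(1))$ is a projective bundle [AD2, Proposition 4.10]. So $\pi$ is a $\mathbf P^k$-bundle.

Let $Y^\circ=\pi(U\setminus E)$ and $U^\circ=\pi^{-1}(Y^\circ)$. Both are smooth, $E^\circ=E|_{U^\circ}$ is a bundle of hyperplanes, and $X\setminus Z\to Y^\circ$ is an affine bundle. Adjunction on a fibre gives
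$$K_{U^\circ/X}=(c-1)E^\circ,\qquad c=r-k=b-a\ge2 .$$

Fix a minimal family $M$ and a general $f\in M$. Let $\Psi_f\subset E_{\bar f(0)}$ be the linear space at infinity of the ample part of $f^*F$. It has dimension at least $a-1$. Taking limits of $f+tv$ with $v\in H^0(f^*F(-0))$, we see that through each point of $\Psi_f$ passes a section of $E$ over $\bar f$ which is contracted by $e$.

**Lemma 3.1.** *We have $f^*F=\mathcal O(1)^a\oplus\mathcal O^a$ and $f^*N=\mathcal O(2)\oplus\mathcal O(1)^{b-2}\oplus\mathcal O^{q-b+1}$.*

**Proof.** Take $f,g$ as in (1.3). The deformations of $f$ fixing $f(0)$ sweep out a variety of dimension $r-1$. It meets the leaf through $g(0)$ in dimension $r-1-\rho(M)$.

If $\rho(M)\le b-2$, this dimension is at least $a+1$. The closure of the intersection in $\mathbf P^{2a}$ then meets $\Psi_g$. The image $z$ of a common point lies on a member of $M$ through $f(0)$, because $d=1$. Also $\bar g(\infty)\in\Sigma_z$. By (1.1) this contradicts the choice of $f,g$.

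So equality holds in (2). Hence $H^0(f^*T_X(-1))\to H^0(f^*N(-1))$ is onto and $h^0(f^*N(-2))=1$. Both formulae follow. ∎

All small deformations of $\bar f$ therefore lift. Their tangent directions at a general point $y$ fill a variety $\mathcal C_y\subset\mathbf P(T_yY)$ of dimension $b-2$. Let $\mathcal D\subset T_Y$ be the distribution spanned by the $\mathcal C_y$. By (0.1) it generates $T_Y$ under brackets. We use an observation of Hwang and Mok [H2, §2]:

(HM) *The bracket $\Lambda^2\mathcal D_y\to T_yY/\mathcal D_y$ vanishes on the general tangent spaces of the cone over $\mathcal C_y$.*

Indeed, a one-parameter family of curves $\bar f$ through a fixed point sweeps out a surface tangent to $\mathcal D$. So the bracket kills $\alpha\wedge d\alpha$ on the cone, and hence also $d\alpha\wedge d\alpha$.

**Lemma 3.2.** *The kernel $K$ of $de$ on $T_{E^\circ}$ is a subbundle of rank $c-1$. Near each $u\in E^\circ$, the map $e$ is isomorphic to an open part of the blow-up of a smooth germ $Z_u\subset X$ of codimension $c$. The variety $\mathcal C_y$ is the image of $d\pi:\mathbf P(K|_{E_y})\dashrightarrow\mathbf P(T_yY)$.*

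**Proof.** The Jacobian of $e$ has multiplicity $c-1$ at $u$, so the kernel of $de$ on $T_uU$ has dimension at most $c-1$.

Consider the tangent directions of the contracted sections through $\Psi_f$, for all $\bar f$ through $y$. They fill a subset of $\bigcup_{u\in E_y}\mathbf P(K_u)$ of dimension
$$(b-2)+(a-1)=(k-1)+(c-2).$$
So $\dim K_u=c-1$ for general $u$, hence for all $u$, and this subset is dense. This proves the first and last claims.

Now $e|_{E^\circ}$ has constant rank and defines $Z_u$. The differential $de$ is injective on the normal bundle of $E^\circ$ modulo $TZ_u$. So $e$ lifts locally to the blow-up, and comparing Jacobians shows that the lift is a local isomorphism. ∎

**Lemma 3.3.** *We have $a=1$.*

**Proof.** Suppose that $a\ge2$, and let $\alpha\in\mathcal C_y$ be the direction of $\bar f$. The natural lift of $\Psi=\Psi_f\simeq\mathbf P^{a-1}$ is a connected component of a general fibre of $\mathbf P(K|_{E_y})\dashrightarrow\mathcal C_y$, and this map is regular along it. So its normal bundle is $T_\alpha\mathcal C_y\otimes\mathcal O$. We get a surjection
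$$T_\alpha\mathcal C_y\otimes\mathcal O_\Psi\to N_{\Psi/E_y}=\mathcal O(1)^a .$$
Its kernel at $u$ is the tangent space of the linear space $\mathbf P(d\pi K_u)\subset\mathcal C_y$.

The union $Q$ of these kernels is irreducible. It is the zero set of an $a\times a$ determinant, so it has codimension at most 1. It spans $T_\alpha\mathcal C_y$, since $\mathcal O(1)^a$ has no trivial quotient.

The second fundamental form of $\mathcal C_y$ vanishes on $Q$. So it is zero, or it consists of one quadric of rank at least 3. Such a quadric has zero prolongation, so the third fundamental form vanishes. Thus $\mathcal C_y$ is linear or is a hypersurface in its span.

In both cases a skew form on $\mathcal D_y$ which vanishes on all tangent spaces of the cone is zero. For a hypersurface, such a form would otherwise have rank 2. All tangent hyperplanes would then contain its kernel, making $\mathcal C_y$ a hyperplane.

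By (HM) the distribution $\mathcal D$ is integrable. So $q\le b$, contrary to (1.4b). ∎

From now on $k=2$, $b=c+1$ and $r=c+2$. Let $Y'$ be the normalization of the closure in $\operatorname{Chow}(X)$ of the set of lines $e(E_y)$, and let $\varphi:Y^\circ\to Y'$ be the natural map. The normalized universal line over $Y'$ is $\mathbf P(\mathcal S)$, with tautological bundle $H$. The Chow polarization $\det\mathcal S$ is ample. It has degree 1 on $\bar f$, because $E|_{\bar f}$ is $\mathbf F_1$ with $H$ trivial on the negative section.

**Lemma 3.4.** *We have $Y^\circ=Y$, and $\varphi$ is finite. The variety $Z$ is smooth and $e$ is its blow-up.*

**Proof.** Let $u\in E^\circ$, $y=\pi(u)$ and $z=e(u)$. Let $\tilde X$ be the blow-up of $Z_u$ in a small neighbourhood of $z$, with exceptional divisor $\tilde E$. Let $P\simeq\mathbf P^{c-1}$ be the fibre over $z$, and view $u$ as a point of $P$. We also write $\varphi$ for the induced meromorphic map $\tilde X\dashrightarrow Y'$.

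*(i) The map $\varphi|_P$.* A very ample system $|j\det\mathcal S|$ pulls back to a subsystem of $|jH|$, whose base scheme on $U^\circ$ is $jE^\circ$. So $\varphi|_P$ is given by forms of degree $j$ with no base point at $u$. On a line not contained in the base locus, the moving part has degree divisible by $j$. Hence such a line either misses the base locus or is contracted. It follows that $\varphi|_P$ is the projection from a linear space $B$, possibly empty, followed by a finite map.

Leaves near $U_y$ with the same line at infinity pass through $z$. So $B=\emptyset$ if and only if $\varphi$ is quasi-finite at $y$. Let $Y^1\subset Y^\circ$ be the open set where this holds.

*(ii) $Y^1\neq\emptyset$.* For general $u$, a contracted section through $u$ over a general $\bar f$ has degree $-1$ on $E$. So it corresponds to a line in $P$. This line is not contracted by $\varphi$, so it misses $B$. On it, the relative tangent bundle of the projection from $B$ is a sum of copies of $\mathcal O(1)$. If $B\ne\emptyset$, then $T_{Y/Y'}$ would give a subsheaf of $N$ of slope at least 1 on $f$. This is impossible.

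*(iii) If $y\in Y^1$, then $\Sigma_z\subset Y^1$.* After shrinking, $\varphi$ is holomorphic on $\tilde X$ and finite on the fibres of $\tilde E\to Z_u$. The image in $X$ of a point $u'\in\tilde E$ lies on the line $\varphi(u')$, because this is true near $u$. So the fibres of $\varphi$ meet $\tilde E$ in dimension at most 1. After shrinking again, they have dimension at most 2.

Each plane $e(U_{y_1})$ is a limit of general ones. Since $\tilde X$ is proper over our neighbourhood of $z$, the plane lies there in the image of one fibre of $\varphi$. Consequently only finitely many planes pass through a nearby point outside $Z_u$, and no plane lies in $Z_u$.

So $Z=Z_u$ near $z$, and $e^{-1}(z)\subset U^\circ$. By (3.2), the connected fibre $e^{-1}(z)$ is étale over $P$, and $U\simeq\tilde X$ near it. The fibre of $\varphi$ through a point of $\Sigma_z$ lies in $\Sigma_z$, so it is finite.

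*(iv)* Start with a general point $Y_0=\{y\}$. Let $Y_{i+1}$ be the union of the $\Sigma_z$ for $z\in e(E|_{Y_i})$. These sets are closed in $Y$, and they lie in $Y^1$ by (iii). Every curve $\bar f$ meeting $Y_i$ lies in $Y_{i+1}$. By (0.1), we get $Y_i=Y$ for large $i$. So $Y^1=Y$, and (iii) describes $e$ everywhere. ∎

Thus $E=\mathbf P(\mathcal S)$ is a $\mathbf P^1$-bundle over $Y$ and a $\mathbf P^{c-1}$-bundle over $Z$. Since $U$ has Picard number 2, the varieties $Y$ and $Z$ have Picard number 1. Write $\deg K|_{E_y}=-(c+\tau)$. By adjunction,
$$-K_Z=(c+\tau+2)H,\qquad c_1(N_{Z/X})=-\tau H .$$

**Lemma 3.5.** *We have $c\ge3$ and $\tau\ge2$.*

**Proof.** Recall that $q\ge2c+2$. A Fano manifold whose elementary contractions are all smooth $\mathbf P^1$-fibrations is a complete flag manifold [OSWW]. If $c=2$, this gives $q+1=\dim E\le6$, which is absurd.

Suppose that $\tau\le1$. For general $y$, let $\bigoplus_{i=1}^{c-1}\mathcal O(-m_i)$ be the saturation of $K|_{E_y}$ in $T_yY\otimes\mathcal O$. A trivial summand would lie in the kernel of $d\varphi$. So all $m_i\ge1$, and $\sum(m_i-1)\le2$.

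The cone over $\mathcal C_y$ is parametrized by $\sum\lambda_iv_i(t)$ with $\deg v_i=m_i$. In particular $\operatorname{rk}\mathcal D\le2c$. Let $\omega$ be a skew form vanishing on its tangent spaces. Then $\omega(v_i(t),v_j(t'))$ is divisible by $(t-t')^2$, and by $(t-t')^3$ if $i=j$. It can be non-zero only if $i\ne j$ and $m_i=m_j=2$, or if $i=j$ and $m_i=3$. So a non-zero $\omega$ is unique up to a scalar, and it has rank 6 or 4.

By (HM), $\mathcal D'=\mathcal D+[\mathcal D,\mathcal D]$ has rank at most $2c+1$. We claim that it is integrable. If $\mathcal D'\neq\mathcal D$, let $v$ be a local section of $\mathcal D$. Choose sections $w,w'$ which are $\omega$-orthogonal to $v$ and satisfy $\omega(w,w')\ne0$. The Jacobi identity gives $[v,[w,w']]\in\mathcal D'$, which proves the claim. Hence $q\le2c+1$, a contradiction. ∎

**Proposition 3.6.** *We have $n\ge r+8$ and $n\ge2r+2$.*

**Proof.** Put $\nu=\dim Z=n-c$, so that $\nu\ge c+4\ge7$. Suppose the claim is false. Then $\nu\le9$ or $\nu\le c+5$. In particular $\nu-c\le6$. By (3.5), either $Z$ has index at least $\nu-1$, or $(c,\nu,\tau)=(3,9,2)$.

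On $E$ put $H'=-E|_E$. Then $H,H'$ are the Chern roots of $\mathcal S$, so $H^iH'^j=-H^jH'^i$ when $i+j=\dim E$. Let $\sum s_i=c(N_{Z/X})^{-1}$, so that $s_i=e_*H'^{\,c-1+i}$. Put $u_i=s_iH^{\nu-i}/H^\nu$ and $\ell=\nu-c+1$. We get
$$u_0=1,\qquad u_1=\tau,\qquad u_i=-u_{\ell-i}\ \ (0\le i\le\ell),\qquad u_i=0\ \ (\ell<i\le\nu). \tag{3}$$

*First let the index be at least $\nu-1$.* By the theorems of Kobayashi–Ochiai and Fujita [F1], such a Fano manifold of dimension at least 7 is a weighted complete intersection. By the Lefschetz theorem, $c_i(N_{Z/X})=\gamma_iH^i$ up to a middle-dimensional class killed by $H$. For $u(t)=\sum u_it^i$ and $\gamma(t)=\sum\gamma_it^i$ this gives
$$u(t)\gamma(t)=1+\alpha t^\nu+\beta t^{\nu+1}.$$
Here $\alpha+\beta=-1$, because $u(1)=0$.

The right side has no triple root, and $\ell\ge5$. So $u$ has a root $\zeta\ne1$, and by (3) $\zeta^{-1}$ is a root too. Hence $(\alpha+\beta\zeta)(\alpha+\beta\zeta^{-1})=1=(\alpha+\beta)^2$, which forces $\alpha\beta=0$.

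Thus $u(t)/(1-t)$ is a product of distinct cyclotomic polynomials $\Phi_j$ with $j\ge2$, of total degree $\nu-c\le6$. Its linear coefficient is $\tau+1\ge3$. The linear coefficient of $\Phi_j$ is at most 1, and in degree at most 6 it equals 1 only for $j=2,3,5,7$. Any three of these polynomials have total degree at least 7. This is a contradiction.

*Now let $(c,\nu,\tau)=(3,9,2)$.* Then $Z$ is a 9-fold of index 7. By Mukai's classification ([Mu], [Me], see also [BKM]), it is a weighted complete intersection or a hyperplane section of the spinor 10-fold. So $b_4(Z)=1$.

Write $c_2(N_{Z/X})=\lambda H^2$ and $c_3(N_{Z/X})H^6=\kappa H^9$, with $\lambda,\kappa\in\mathbf Q$. Then
$$u_2=4-\lambda,\quad u_3=8-4\lambda-\kappa,\quad u_4=2u_3-\lambda u_2-2\kappa,\quad u_5=2u_4-\lambda u_3-\kappa u_2 .$$
The relation $u_4=-u_3$ gives $5\kappa=\lambda^2-16\lambda+24$. The relation $u_5=-u_2$ then becomes
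$$2\lambda^3-14\lambda^2+75\lambda-108=0 .$$
This cubic is strictly increasing, negative at $3/2$ and positive at $2$. So it has no rational root. ∎

This completes the proof of Theorem 2(2).

## 4. The case $b=2$ and stability

Assume $b=2$ and fix a minimal family $M$. For general $f\in M$ we have
$$f^*N=\mathcal O(2)\oplus\mathcal O^{q-1},\qquad f^*F=\mathcal O(1)^a\oplus\mathcal O^{k-a}.$$
So a finite number $m$ of the curves $\bar f(\mathbf P^1)$ pass through a general $y\in Y$, with distinct tangents. We call them the *sheets* at $y$. Monodromy permutes them transitively, and $m\ge2$ by (0.1).

**Lemma 4.1.** *Along a general member of any family, some sheet is moved by monodromy.*

**Proof.** The sheets define an irreducible finite cover of $X$ of degree $m$. Since $X$ is simply connected, the cover is branched along a divisor, which is ample. Our curve meets this divisor transversally at general points. ∎

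Say that $u\in E$ is *of type $C$* if $\Sigma_{e(u)}=C$ and, for all $z\in Z$ near $e(u)$, the set $\Sigma_z$ is the image of a general minimal curve and varies continuously with $z$. This is an open condition on $u$ if $C$ is allowed to vary.

**Lemma 4.2.** *Let $L=U_y$ be general.*

(a) *Let $l\subset L$ be a minimal curve not contained in $E$. Then all points of $l\cap E$ are of one type, which is locally constant in $l$.*

(b) *Let $\Delta\subset E\cap L$ be irreducible and contain a point of type $C$. Then $\Sigma_z\supset C$ for all $z\in e(\Delta)$, with equality for general $z$. If $\Delta$ is a divisor of $L$, then $e(\Delta)$ stays fixed as $y$ moves along $C$. So does its special locus, by which we mean the closure of $\{z\in e(\Delta):\Sigma_z\ne C\}$.*

(c) *Let $f$ be general in any family, with $\bar f(0)=y$. If a section $\sigma\subset E$ over $\bar f$ has $\sigma(0)$ of type $C$, then $C$ is not moved along $f$.*

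(d) *For each sheet $C$, a general point of $L$ lies on an $a$-dimensional closed subvariety $V\subset L$ such that all points of $V\cap E$ are of type $C$.*

**Proof.** (a) We use the sheets of the family of $l$. Parametrize $l$ so that $l(0)\notin Z$ and $z=l(\infty)\in Z$. Near $y$ the sheets are the fibres of submersions $t_i$ to their parameter space. The germ of the family at $l$ is irreducible. So for one index $i$, every $g$ near $l$ lies over the curve with parameter $t(g)=t_i(\pi g(0))$.

Only finitely many sheets pass through a general point, so $t$ is constant on the fibres of the submersion $g\mapsto g(\infty)$. It descends to a holomorphic map near $z$. By continuity, for $z'$ near $z$ the set $\Sigma_{z'}$ lies in the irreducible curve with parameter $t(z')$. For $z'\in Z$ it has positive dimension, so the two are equal.

(b) The sheets at $y$ are finite in number, so the points of $\Delta$ near the given one have type $C$. This gives the first claim. It follows that $e(\Delta)\subset e(E\cap U_{y'})$ for all $y'\in C$, which gives the rest.

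(c) For $s$ near $0$, the set $\Sigma_{e\sigma(s)}$ is the continuation of the sheet $C$. By constructibility it is an irreducible curve for all but finitely many $s$. So the continuation is single-valued.

(d) Take a general $g\in M$ over $C$ with $g(\infty)$ the given point. Let $V$ be the closure of the set of values at $\infty$ of the liftings through $g(0)$. A point of $V\cap E$ comes from a limit consisting of a minimal leg and a contracted section. Now apply (a) to the leg. ∎

**Proposition 4.3.** *If $d=1$, then $k\ge3a$.*

**Proof.** Let $f\in M$ be general. Choose $V\ni f(0)$ and $V'\ni f(\infty)$ as in (4.2d), for sheets which are moved along $f$. The liftings meeting $V$ and $V'$ depend on at least $k+a-2(k-a)=3a-k$ parameters.

If $3a>k$, take a degenerate limit. It has only one component of positive degree. So one of the two marked points lies on $\sigma$, contrary to (4.2c). ∎

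**Proposition 4.4.** *The case $(d,a,k)=(1,1,3)$ does not occur.*

**Proof.** Here $r=3$ and $q\ge6$. Let $f\in M$ be general, with $f(0)\in L$, and put $C_2=\bar f(\mathbf P^1)$. Let $C_1$ be a sheet which is moved to $C_3$ along $f$. Then $m\ge3$. Only finitely many lines in $L$ pass through a general point, and they include a leg of each type.

*Step 1: $L$ is a del Pezzo threefold.* By [F2], [An], the pair $(L,H)$ has a terminal birational model $(L',H)$ with $H$ nef and big, for which one of the following holds.

- The pair is $(\mathbf P^3,\mathcal O(1))$, a quadric, a scroll over a curve, or the cone over the Veronese surface.
- The divisor $K_{L'}+2H$ is nef.

In the first case, infinitely many lines or just one line pass through a general point. This is not so.

So $K_{L'}+2H$ is nef, hence semiample. It is trivial on our lines, since they have anticanonical degree 2 on a resolution. A general fibre of the associated map contains three lines through a general point. Hence it is neither a line nor a quadric surface, and $K_{L'}+2H\equiv0$. Riemann–Roch and vanishing then give $K_{L'}\sim-2H$.

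Thus $L$ has canonical Gorenstein singularities, and $D=K_{U/X}|_L$ is a member of $|H|$ with support $E\cap L$. It has components of all types, so $H^3\ge3$ and $H$ is very ample on $L$ [F1].

A general hyperplane section $S$ is a del Pezzo surface with Du Val singularities. Such a surface has at most two singular points in degree $\ge6$, at most three lines in degree 7, and at most one line in degree $\ge8$. Let $\tilde D$ be the pull-back of $D$ to the minimal resolution of $S$. It is connected and anticanonical.

We use the smoothness of $X$ as follows. Let $v$ be a divisorial valuation of $L$, varying with $y$, whose centre has codimension $j$. Suppose that the image of this centre in $X$ stays fixed along $\rho$-dimensional subvarieties of $Y$. Then $v$ gives a valuation of $X$ whose centre has codimension at least $j+\rho$. Its log discrepancy is $A_L(v)+v(D)$, where $A_L$ denotes log discrepancy on $L$. Hence
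$$j+\rho\le A_L(v)+v(D). \tag{4}$$

*Step 2: planes in $D$.* Let $\Delta_1$ be a component of $D$ through the foot of a general leg of type $C_1$. Let $w\in\Delta_1$ be a general point of type $C_1$. The limits of liftings of $\bar f$ through $w$ depend on at least one parameter. By (4.2c), each consists of a line in $\Delta_1$ through $w$ and a contracted section. By (4.2b), each line occurs only finitely often.

So $\Delta_1$ is a plane, and it contains a curve $\Theta$ through whose points pass contracted sections over $\bar f$. Monodromy gives conjugate planes of all types.

These planes have multiplicity 1 in $D$. Otherwise $H^3\ge6$, and $L$ is singular at the feet of the legs. The feet of each type fill at least a curve, since $L$ is not a cone. So $S$ would have three singular points.

Let $\ell_1\subset\tilde D$ be the curve given by $\Delta_1$. Like every smooth rational component of multiplicity 1, it satisfies
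$$\ell_1\cdot(\tilde D-\ell_1)=2. \tag{5}$$

Move the base point $s$ along $\bar f$. The contracted sections through the curves $\Theta(s)$ fill an irreducible family of dimension 1 or 2. Their values at $0$ form an irreducible variety $\Theta^*\subset D$. It is invariant under monodromy along $f$, and $e(\Theta^*)$ stays fixed along $C_2$.

*Step 3: $\Theta^*$ is a surface.* Consider the divisors of $U$ swept out by $\Theta^*$ and by $\Delta_1$. The image in $X$ of the first lies in the image of the second, and does not contain its general point. So it has codimension at least 3, and $\Theta^*$ has multiplicity at least 2 in $D$.

Since $S$ contains three lines, $H^3\le7$. If $\Theta^*$ had another conjugate, we would get $H^3=7$ and five lines on $S$. So $\Theta^*$ is invariant under all monodromy. Then $e(\Theta^*)$ stays fixed along every sheet, and it is constant by (0.1). The multiplicity of $\Theta^*$ is at most 4. So (4) gives $q\le4$, a contradiction.

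*Step 4: $\Theta^*=\Theta$.* Now $\Theta$ also lies in a conjugate plane $\Delta_3$ of type $C_3$, so it is a line. Its image is a component of the special loci of $e(\Delta_1)$ and $e(\Delta_3)$. Hence it stays fixed along $C_1$, $C_2$ and $C_3$, and (4) applies with $j=2$ and $\rho\ge2$.

If $S$ were singular at $S\cap\Theta$, an exceptional curve meeting $\ell_1$ would give $A_L(v)+v(D)\le3$ by (5). So $S$ is smooth there. The blow-up of $\Theta$ then has $A_L(v)+v(D)\le5$, whence $\rho\le3$. If $m=3$, then $\rho=q$ by (0.1), which is absurd.

So $m\ge4$. The curves given by $\Delta_1$ and $\Delta_3$ meet transversally. Applying (5) successively shows that $\tilde D$ is a reduced polygon. It contains at most six lines, so $\Delta_1$ has exactly one conjugate of each type.

Monodromy along $f$ acts on the polygon through the reflection which fixes the vertex $S\cap\Theta$ and the side of type $C_2$. This reflection fixes no other side or vertex, so it moves a fourth sheet $C_4$. Apply the preceding steps to $C_4$. They show that its side contains a fixed vertex, which is impossible. ∎

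**Proposition 4.5.** *The case $(d,a,k)=(2,2,4)$ does not occur.*

**Proof.** *Step 1: there are no free cubics.* Let $f$ be a general free cubic. Take $V\ni f(\infty)$ as in (4.2d), for a sheet $C$ moved along $f$. The liftings through $f(0)$ which meet $V$ depend on at least one parameter. Their value at $\infty$ varies, since otherwise a limit would have two legs. So some limit has its second marked point in $V\cap E$.

By (1.2) and (4.2c), this point is joined to $\sigma$ by a vertical curve of positive degree in $E$. Hence that curve is a line, the leg is minimal, and $\sigma$ is contracted to a point $z$. By (4.2a), $\Sigma_z=\bar f(\mathbf P^1)$. By (4.2b), $\Sigma_z\supset C$. So $C=\bar f(\mathbf P^1)$, which is not moved along $f$. This is a contradiction.

*Step 2: quartics in a leaf.* Let $f\in M$ be general, $x=f(0)\in L$ and $C_2=\bar f(\mathbf P^1)$. Let $C_1$ be a sheet moved along $f$. Let $l_i$ be a general leg through $x$ of type $C_i$.

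Near $l_i$ the minimal curves through $x$ form a smooth surface in which the liftings are dense. The legs are the members tangent to $L$ at $x$, so they form a curve. Therefore, on a log resolution $\tilde L$ of $(L,E|_L)$, we have $-K_{\tilde L}\cdot l_i\ge3$, and $l_i$ meets the boundary once, transversally. Let $\Delta_i\subset L$ be the image of the boundary component which it meets.

Smoothing $l_1\cup l_2$ gives an irreducible variety, of dimension at least 10, of quartics $g:\mathbf P^1\to L$. A general one meets $E$ only in a general point of $\Delta_1$ and a general point of $\Delta_2$.

Require $g(0)=x$, $g(\infty)\in\Delta_1$ and $g(1)\in\Delta_2$. Let $\mathcal N$ be the normalized closure, in the space of stable maps, of the component through $l_1\cup l_2$. Then $\dim\mathcal N\ge4$. Let $\psi$ be the cotangent line bundle at the marked point $0$. The differential of the coordinate $s$ is a section $\epsilon$ of $\psi$. It vanishes exactly where a node separates $0$ from $\{1,\infty\}$.

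Where $\epsilon=0$, the component through $0$ is not contracted. Otherwise one minimal curve through $x$ would contain both other marked points, contrary to (4.2a,b). So $\epsilon$ and the Taylor coefficients of $g$ in the coordinate $s/\epsilon$ are sections of powers of $\psi$ without common zero. Hence $\psi$ is semiample and big.

By Step 1, the locus $\{\epsilon=0\}$ splits into two parts.

- On the first part $B$, the component through $0$ is minimal.
- On the second, this component is a quartic $\gamma$, and the other two marked points map to one point $\gamma(\infty)\in\Delta_1\cap\Delta_2$.

The set $B$ is disconnected. Indeed, the type of the minimal component is locally constant on $B$. Both $C_1$ and $C_2$ occur, as one sees by sliding either curve of $l_1\cup l_2$ along the other to its foot.

By the divisor relation of [LP], $4\psi-\operatorname{ev}_\infty^*H$ is represented by an effective divisor. It is supported on the maps having a node which separates $0$ from $\infty$, with positive degree on the side of $\infty$. This support meets $\{\epsilon=0\}$ exactly in $B$.

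Suppose that the points $\gamma(\infty)$ filled at most a curve. Take two sections of a multiple of $H$ without common zero on that curve. Together with $\epsilon$ they exhibit $B$ as the intersection of three members of multiples of $\psi$. Such an intersection is connected, since $\dim\mathcal N\ge4$. This is a contradiction.

So the points $\gamma(\infty)$ are dense in some irreducible $\Theta\subset\Delta_1\cap\Delta_2$ of dimension at least 2. By (4.2b), the $\Delta_i$ are divisors, $\Theta$ is a surface, and $e(\Theta)$ is a component of both special loci. Hence $e(\Theta)$ stays fixed along $C_1$ and $C_2$.

*Step 3: $L$ is generically smooth along $\Theta$.* Let $\gamma$ be general, and let $F_\gamma\subset\gamma^*T_X$ be the subbundle generically equal to $F$. It contains $\gamma^*T_{\tilde L}$, so it is globally generated. The natural map
$$T_yY\otimes\mathcal O\to\gamma^*T_X/F_\gamma$$
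is generically bijective. We can move $y$ along $C_1$ or $C_2$ and deform $\gamma$ with it, keeping the point $e\gamma(\infty)$ fixed. So the map has corank at least 2 at $\infty$. Hence $\deg F_\gamma\le6$ and $h^0(F_\gamma)\le10$.

But $H^0(F_\gamma)$ is the tangent space at $\gamma$ of the scheme of maps lying over $y$, and this scheme has dimension at least 10. So it is smooth at $\gamma$, and evaluation at $\infty$ has rank 4. Thus the normal fourfold $L$ is smooth at $\gamma(\infty)$.

Every component of $E\cap L$ through that point therefore meets the nearby quartics $g$. So $\Delta_1$ and $\Delta_2$ are the only components containing $\Theta$.

*Step 4.* The contracted sections over $\bar f$ form a projective family, finite over $X$. An irreducible component $\mathcal P$ of it sweeps out $\Delta_2$ at $s=0$, and an irreducible subvariety of $\mathcal P$ sweeps out $\Theta$. Evaluating at other values of $s$ shows that $\Delta_2$ and $\Theta$ are invariant under monodromy along $f$. By Step 3, so is $\Delta_1$. Then $C_1$ is not moved along $f$, a contradiction. ∎

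Propositions 4.3–4.5 prove Theorem 2(3). It remains to collect the numerical consequences.

**Proof of Theorem 1.** Suppose that $T_X$ is not stable. Then $r\ge2$ by Reid's theorem, and $n=k+q\ge2rd$ by (1.4b).

(2) If $n\le2r+1$, then $d=1$. If $k>2a$, then $q>2b$ by (1), and so $n\ge2r+2$. Hence $k=2a$, contrary to Theorem 2(2).

(1) Let $n\le r+7$. If $d\ge2$, then $r=d=2$ and $n\le9$. This forces $a=b=2$ and $k=4$, contrary to Theorem 2(3).

So $d=1$, and $k\ge2a+1$ by Theorem 2(2). Inequality (1) gives
$$7\ge n-r=(k-a)+(q-b)\ge\frac{(k-a)(a+b)}{a}.$$
If $b\ge3$, the right side is at least $a+4+3/a>7$. So $b=2$, and $k\ge\max(3a,4)$ by Theorem 2(3). The right side is then at least 9 for $a=1$, and at least 8 for $a\ge2$. This is a contradiction.

(3) By part (1), only $(n,r)=(11,3)$ remains. There $d=1$, $a=1$, $b=2$ and $k\le3$, contrary to Theorem 2(3). ∎
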